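\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defna}{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\Q{\mathcal{Q}}
\def\eps{\varepsilon}
\def\ba{\mathbf{a}}
\def\one{\mathbf{1}}

\begin{document}
\title{Sharp sparse bounds for discrete Radon transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sparse bounds for discrete singular Radon transforms, their maximal truncations and the associated maximal averages along every polynomial mapping. They hold in the whole interior of the $\ell^p$-improving region of the single scale averages. We determine this region for all polynomial curves of degree at most three and for the moment curve in every dimension. In particular we find the sharp range, up to its boundary, for the discrete cubic Hilbert transform.
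\end{abstract}
\maketitle

\section{Introduction}

Let $P:\Z^d\to\Z^n$ be a nonzero polynomial mapping with integer coefficients and $P(0)=0$. Let $K$ be a kernel on $\R^d$ with
\[ |t|^d|K(t)|+|t|^{d+1}|\nabla K(t)|\le 1\quad(|t|\ge1),\qquad \sup_{\lambda\ge1}\Big|\int_{1\le|t|\le\lambda}K(t)\,dt\Big|\le1 .\]
We study the singular Radon transform and its maximal truncation,
\[ T_Pf(x)=\sum_{t\in\Z^d\setminus\{0\}}f(x+P(t))K(t),\qquad T_P^*f(x)=\sup_{\lambda\ge 1}\Big|\sum_{0<|t|\le\lambda}f(x+P(t))K(t)\Big|, \]
together with the averages
\[ \mathsf A_Nf(x)=N^{-d}\sum_{|t|\le N}f(x+P(t)),\qquad A_P^*f=\sup_{N\ge1}\mathsf A_N|f|. \]

These operators are bounded on $\ell^p$ for $1<p<\infty$, by work of Bourgain \cite{Bou}, Ionescu and Wainger \cite{IW} and Mirek, Stein and Trojan \cite{MST}. Culiuc, Kesler and Lacey \cite{CKL} proved a sparse bound for $P(t)=t^3$, $K(t)=1/t$. Anderson, Hu and Roos \cite{AHR} extended it to \emph{admissible} mappings, which are defined by a {\L}ojasiewicz inequality and a condition on the coefficients. In both papers the exponents stay close to $(2,2)$. Two problems are raised in \cite{AHR}: to treat every $P$, and to find the sharp range of exponents, already for $t^3$. We solve the first. We solve the second, up to the boundary of the range, for a class of mappings that includes $t^3$.

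\begin{defna}
We call $P=(P_1,\dots,P_n)$ \emph{reduced} if the homogeneous parts of top degree of $P_1,\dots,P_n$ are linearly independent. We then write $D_\nu=\deg P_\nu$, $D=D_1+\dots+D_n$ and $k=\max_\nu D_\nu$.
\end{defna}

Admissible mappings are reduced. Being reduced is only a choice of coordinates. Order the monomials by decreasing degree and bring the coefficient matrix into echelon form. This gives $U\in GL_n(\Z)$ with $UP=(P',0)$ and $P'$ reduced, and our operators act separately on the slices $U^{-1}(\Z^{n'}\times\{z\})$. So the results below apply to every $P$, with cubes taken in these coordinates.

As in \cite{AHR}, a \emph{$P$-cube} of sidelength $\ell\ge1$ is the set of lattice points in a product of intervals of lengths $\ell^{D_1},\dots,\ell^{D_n}$. A family $\mathcal S$ of $P$-cubes is \emph{$\sigma$-sparse} if there are disjoint sets $E_Q\subset Q$ with $|E_Q|\ge\sigma|Q|$. Put $\langle f\rangle_{Q,r}=(|Q|^{-1}\sum_Q|f|^r)^{1/r}$. An operator $T$ \emph{has an $(r,s)$ sparse bound} if for each $\sigma\in(0,1)$ there is $C$ such that all finitely supported $f,g$ admit a $\sigma$-sparse family $\mathcal S$ with
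\[ |\langle Tf,g\rangle|\le C\sum_{Q\in\mathcal S}|Q|\langle f\rangle_{Q,r}\langle g\rangle_{Q,s}. \]

Throughout, $\tau=\frac1r+\frac1s-1$. For $\tau\ge0$ consider the $\ell^p$-improving estimate
\begin{equation}\label{imp}
\|\mathsf A_Nf\|_{s'}\le C_\eps N^{\eps-D\tau}\|f\|_r\qquad\text{for all }\eps>0,\ N\ge1,
\end{equation}
which is trivial for $\tau=0$. Let $\Omega(P)$ be the interior of the convex hull of $(0,0)$ and all points $(\frac1r,\frac1s)$ at which \eqref{imp} holds. For $M\ge1$ let $\mathcal R_M$ be the open quadrilateral with vertices
\[ (0,0),\quad(1,0),\quad\big(\tfrac{M}{2M-1},\tfrac M{2M-1}\big),\quad(0,1). \]
Finally put $\mathcal K_j=j\binom{k+j}{j+1}$, and let $M(d,k)$ be the least integer $M$ with $dM\ge\mathcal K_d$ and $2M-1\ge\mathcal K_d-\mathcal K_{d-1}$. For instance $M(1,k)=k(k+1)/2$.

\begin{thma}\label{thmA}
Let $P$ be reduced.
\begin{enumerate}
\item[(i)] If $(\frac1r,\frac1s)\in\Omega(P)$, then $T_P$, $T_P^*$ and $A_P^*$ have $(r,s)$ sparse bounds.
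\item[(ii)] The region $\Omega(P)$ contains $\mathcal R_{M(d,k)}$.
\item[(iii)] Suppose that $\max_\nu|P_\nu(t)|^{1/D_\nu}\gtrsim|t|$ for large $|t|$, as is always the case if $d=1$. If $A_P^*$ has an $(r,s)$ sparse bound, then $(\frac1r,\frac1s)\in\overline{\Omega(P)}$.
\end{enumerate}
\end{thma}

A reduced curve ($d=1$) has distinct degrees, and we call $D_1<\dots<D_n$ its \emph{type}.

\begin{thma}\label{thmB}
We have $\Omega(P)=\mathcal R_{D/d}$ in each of the following cases.
\begin{enumerate}
\item[(a)] $P$ is a reduced curve of degree at most three, or of type $(1,4)$.
\item[(b)] $P$ is a curve of type $(1,2,\dots,k)$, such as the moment curve.
\item[(c)] $P(t)=(t^{\ba})_{0<|\ba|\le k}$ is the universal mapping of \cite{IW}, and $d\le2$ or $k\le2$.
\end{enumerate}
In these cases $A_P^*$ has no sparse bound outside $\overline{\mathcal R_{D/d}}$. Neither has $T_P$, provided that $|K(t)|\gtrsim|t|^{-d}$ and $P$ is injective outside a bounded set.
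\end{thma}

Thus the cubic Hilbert transform has an $(r,s)$ sparse bound if $\max(\frac3r+\frac2s,\frac2r+\frac3s)<3$, and has none if this maximum exceeds $3$.

\medskip
\noindent\emph{Remark.} By \cite[\S6]{BFP}, Theorem \ref{thmA} gives bounds on $\ell^p(w)$ for $r<p<s'$ and $w\in A_{p/r}\cap \mathrm{RH}_{(s'/p)'}$, with the weight classes defined by $P$-cubes. In contrast to \cite{AHR}, part (ii) reaches every $p\in(1,\infty)$.
\medskip

The closest earlier results are the following. Han, Lacey and Yang \cite{HLY} proved sparse bounds in $\mathcal R_2$ for the maximal function along the squares. The region $\Omega(P)$ was known for quadratic curves and for paraboloids \cite{HLY,HKLMY,DDL,DHV}. On the diagonal $r=s$, Han, Kova\v{c}, Lacey, Madrid and Yang \cite{HKLMY} proved \eqref{imp} for the moment curve up to $\frac1r=\frac{2D+1}{4D}$, and hence for $t^3$ up to $\frac1r=\frac{13}{24}$. The sharp values are $\frac D{2D-1}$ and $\frac35$. Dendrinos, Hughes and Vitturi \cite[Conjecture 1]{DHV} conjectured the optimal $\ell^p\to\ell^q$ bounds for all curves. For the curves in Theorem \ref{thmB}, their conjecture follows from the estimates of \S\ref{sec:region} by interpolation with the trivial bounds.

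One expects $\Omega(P)=\mathcal R_D$ for every reduced curve, and we do not prove this. For $P(t)=t^4$ we obtain all of $\mathcal R_4$ except its tip $\frac1r+\frac1s\ge\frac98$. We make no claim about sparse bounds on the boundary of $\Omega(P)$.

The proof of Theorem \ref{thmA} uses no sparse bound for a real-variable Radon transform, and this is why the hypotheses of \cite{AHR} disappear. We estimate instead a maximal operator of the kind introduced by Lerner \cite{Ler}. The main observation is that on the major arcs an average at a small scale already produces the Gauss sums. The large scales of $T_P$ therefore factor through a small average and inherit its improving property. The remaining scales are handled by a bootstrap argument in the manner of Nagel, Stein and Wainger \cite{NSW}; see \cite{Slo} for an earlier use in the discrete setting. Theorem \ref{thmB} rests on counting walks, as in Christ's method of refinements \cite{Chr} and its discrete versions \cite{Obe,Kim,DHV}. We combine it with Weyl differencing and with a shifting argument that has been used for inhomogeneous Vinogradov systems \cite{BH,Woo22}.

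\medskip
\noindent\emph{Structure of this paper.} Tools are collected in \S\ref{sec:prelim}. In \S\ref{sec:approx} we decompose the operator and reduce Theorem \ref{thmA}(i) to three propositions, which are proved in \S\ref{sec:single}, \S\ref{sec:major} and \S\ref{sec:minor}. The remaining assertions are proved in \S\ref{sec:region}, which is independent of \S\S\ref{sec:approx}--\ref{sec:minor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
From now on $P$ is reduced. Constants may depend on $P$, the exponents, $\sigma$ and $\eps$. The number $\eps>0$ is arbitrary, and $\eps$, $\gamma>0$ and $C$ may change from line to line. We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z\in\R$ to $\Z$. Put
\[ \delta_jx=(2^{jD_\nu}x_\nu)_\nu,\qquad \omega_j(x)=2^{-jD}(1+|\delta_{-j}x|)^{-D-1}. \]
For $j\ge0$ let $\Q_j$ be the partition of $\Z^n$ by the boxes $\delta_j(z+[0,1)^n)$, $z\in\Z^n$. These \emph{dyadic} cubes are nested, and $Q_j(x)$ is the one containing $x$. For $Q\in\Q_j$ let $Q^*$ be a concentric $P$-cube of sidelength $C2^j$ containing $Q+P(t)$ for all $|t|\le2^j$. Let $\M$ be the Hardy--Littlewood maximal operator over $P$-cubes. Then
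\begin{equation}\label{HL}
\omega_l*|f|(y)\lesssim\M f(x)\qquad(y\in Q_j(x),\ l\ge j).
\end{equation}

Write $P(t)=\sum c_\ba t^\ba$. Since $P$ is reduced, there are \emph{pivot} multiindices $\ba(1),\dots,\ba(n)$ with $|\ba(\nu)|=D_\nu$ such that the matrix with columns $c_{\ba(\nu)}$ is invertible. It is block triangular when the indices are grouped by degree. Hence each coordinate $\xi_\nu$ of $\xi\in\R^n$ is a fixed rational combination of the numbers $\xi\cdot c_\ba$ with $|\ba|\ge D_\nu$.

\subsection{Dyadic decomposition}
A \emph{bump at scale $i\ge0$} is a function $b$ on $\R^d$ supported in $\{|t|\le2^i\}$ with Lipschitz constant $O(2^{-i(d+1)})$. Set $T_bf(x)=\sum_tb(t)f(x+P(t))$. Let $a_i(t)=c2^{-id}(1-2^{-i}|t|)_+$ with $\int a_i=1$, and $A_i=T_{a_i}$. Then
\[ |T_bf|\lesssim A_i|f|\lesssim\mathsf A_{2^i}|f|\lesssim A_{i+1}|f|. \]
A \emph{cancellative sequence} is a finite sequence $(K_i)_{0\le i\le I}$, where $K_i$ is a bump at scale $i$ and $\int K_i=0$ for $i\ge1$. We write $T_i=T_{K_i}$ and $T_{\ge i}=\sum_{i\le l\le I}T_l$. No constant will depend on $I$. The choice $K_0=a_0$, $K_i=a_i-a_{i-1}$ gives $A_i=\sum_{l\le i}T_l$.

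To treat $K$, take a smooth radial $\psi$ supported in $\{\frac14\le|t|\le1\}$ with $\sum_i\psi(2^{-i}t)=1$ for $t\neq0$. Put $k_i=\psi(2^{-i}\cdot)K$ for $i\ge2$. The cancellation condition gives $c_i:=\sum_{2\le l\le i}\int k_l=O(1)$. So $K_0=K_1=0$, $K_i=k_i-c_ia_i+c_{i-1}a_{i-1}$ defines cancellative sequences, and
\begin{equation}\label{trunc}
|T_Pf|\le T_P^*f\lesssim\sup_i\Big|\sum_{l\le i}T_lf\Big|+\sup_iA_i|f|.
\end{equation}
The sum defining $T_Pf$ converges absolutely for finitely supported $f$, because each fibre of $P$ has $O(N^{d-1})$ points with $|t|\le N$.

\subsection{An exponential sum estimate}
For $m\ge1$ let $\Sigma_m$ be the set of points $a/q\in\R^n/\Z^n$ with $a\in\Z^n$ and $1\le q\le10^m$. We use Weyl's inequality in the following form \cite[Theorem 8.6 and the erratum]{GT}. Let $F(t)=\sum F_\ba t^\ba$ be a real polynomial of degree at most $k$ whose exponential sum over $\{1,\dots,N\}^d$ has modulus at least $\lambda N^d$. Then some positive integer $q\lesssim\lambda^{-C}$ satisfies $\|qF_\ba\|\lesssim\lambda^{-C}N^{-|\ba|}$ for all $\ba\ne0$.

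\begin{lem}\label{weyl}
Let $b$ be a bump at scale $i$. If $\xi\notin\Sigma_m+\{\zeta:|\delta_{i-m}\zeta|_\infty\le\frac14\}$, then
\[ \Big|\sum_tb(t)e(\xi\cdot P(t))\Big|\lesssim2^{-\gamma m}. \]
\end{lem}

\begin{proof}
Call the left side $\lambda$. Divide the support of $b$ into cubes of side $c\lambda2^i$ with $c$ small. On one of them the unweighted average of $e(\xi\cdot P(t))$ is $\gtrsim\lambda$. Apply Weyl's inequality there and translate back. This gives $q\lesssim\lambda^{-C}$ with $\|q\xi\cdot c_\ba\|\lesssim\lambda^{-C}2^{-i|\ba|}$, a conclusion which is trivial if $c\lambda2^i<1$. After multiplying $q$ by a fixed integer we get $\|q\xi_\nu\|\lesssim\lambda^{-C}2^{-iD_\nu}$ for all $\nu$. This contradicts the hypothesis unless $\lambda^{-C}\gtrsim2^m$.
\end{proof}

\subsection{Major arc projections}
For $\Theta:\R^n\to\mathbb C$ with small support, let $\Theta^{[m]}$ be the operator on $\Z^n$ with multiplier $\sum_{\theta\in\Sigma_m}\Theta(\xi-\theta)$. Its kernel is $\check\Theta\,\mathfrak D_m$, where $\mathfrak D_m(x)=\sum_{\theta\in\Sigma_m}e(\theta\cdot x)$. We need the Ionescu--Wainger theorem for canonical fractions. It is due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}, and we quote it from \cite[Theorem 1.9]{KMSZ}, with trivial weight and denominators up to $10^m$.

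\begin{thm}\label{IW}
Let $p_0$ be a positive even integer. Suppose that $\Theta$ is supported where $|\zeta|_\infty\le(4p_010^{p_0m})^{-1}$ and is an $L^{p_0}(\R^n)$ multiplier of norm $A$. Then $\|\Theta^{[m]}\|_{p\to p}\lesssim_{\eps,p_0,n}2^{\eps m}A$ for $p_0'\le p\le p_0$.
\end{thm}

Fix $p_0$ so that the finitely many exponents in use lie in $(p_0',p_0)$. Fix an integer $L_0$ such that $2^{-L_0m}\le(4p_010^{p_0m})^{-1}$ for all $m\ge1$. Let $0\le\eta\le1$ be smooth, equal to $1$ on $[-\frac14,\frac14]^n$ and supported in $[-\frac12,\frac12]^n$. Put $\eta_j=\eta\circ\delta_j$ and $\varphi_j=\check\eta_j$, so that $\eta_j=1$ on the support of $\eta_{j+1}$. Define
\[ \Pi_{m,j}=\eta_j^{[m]}\quad(j\ge L_0m),\qquad\Pi_m^*f=\sup_{j\ge L_0m}|\Pi_{m,j}f|. \]
The arcs around distinct points of $\Sigma_m$ are disjoint. The next lemma is standard, and the proof of (b) follows \cite{MST}.

\begin{lem}\label{LP}
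Let $p_0'<p<p_0$.
\begin{enumerate}
\item[(a)] Let $0\le v,v'\le m$, and let $\lambda_l$ be finitely many measures of total variation $O(1)$ supported in $\delta_l[-C,C]^n$, where $l-v\ge L_0m$. Then $\Theta=\sum_l\widehat{\lambda_l}(\eta_{l-v}-\eta_{l+v'})$ satisfies $\|\Theta^{[m]}\|_{p\to p}\lesssim2^{\eps m}$.
\item[(b)] $\|\Pi_m^*f\|_p\lesssim2^{\eps m}\|f\|_p$.
\item[(c)] Let $V_l$, $l>(L_0+1)m$, be finitely many operators whose multipliers are supported in $\Sigma_m+\{|\delta_{l-m}\zeta|_\infty\le\frac12,\ |\delta_{l+m}\zeta|_\infty\ge\frac14\}$. Then
\[ \max_i\Big|\sum_{l\ge i}V_lf\Big|\le\sum_{c\bmod(2m+2)}\Pi_m^*\Big(\sum_{l\equiv c}V_lf\Big), \]
and within each residue class the multipliers have disjoint supports.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Each $\zeta$ lies in the support of $O(m)$ terms, so $|\Theta|\lesssim m$. Let $|x|_P=\max_\nu|x_\nu|^{1/D_\nu}$. The kernel $\kappa_l$ of the $l$th term satisfies
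\[ \int_{|x|_P>C|y|_P}|\kappa_l(x-y)-\kappa_l(x)|\,dx\lesssim\min\big(1,\ 2^{m-l}|y|_P,\ 2^{l+m}/|y|_P\big), \]
and the sum over $l$ is $O(m)$. By the Calder\'on--Zygmund theorem \cite[Ch.~I]{Ste}, $\Theta$ is an $L^{p_0}$ multiplier of norm $O(m)$. Now apply Theorem \ref{IW}.

(b) Let $q=\mathrm{lcm}(1,\dots,10^m)$, and choose $J\ge L_0m$ with $2^J\ge q$ and $\log J\lesssim m$. Split $[L_0m,j)$ into dyadic intervals. This bounds the supremum over $j\le J$ by $|\Pi_{m,L_0m}f|$ plus $O(m)$ square functions of increments of $\Pi_{m,j}f$ over disjoint intervals. Each of these is controlled by Khintchine's inequality and (a) with $v=0$, $v'=1$. For $j>J$ we have $\Pi_{m,j}f=(q^n\varphi_j\one_{q\Z^n})*\Pi_{m,J}f$. We conclude by the Hardy--Littlewood inequality on each coset of $q\Z^n$.

(c) If $l\equiv i \pmod{2m+2}$, then $\Pi_{m,i-m-1}V_l$ equals $V_l$ for $l\ge i$ and vanishes for $l<i$.
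\end{proof}

\subsection{Sparse forms}
We first check that the value of $\sigma$ is immaterial.

\begin{lem}\label{sigma}
Let $c,\sigma\in(0,1)$. A finite $c$-sparse family with nonnegative weights has a $\sigma$-sparse subfamily carrying a proportion $\gtrsim_{c,\sigma}1$ of the total weight.
\end{lem}

\begin{proof}
Order the cubes by increasing sidelength. The predecessors of $Q$ that meet $Q$ have total size $O(|Q|/c)$. Select each cube independently with probability $\vartheta$. Keep a selected cube $Q$ if its selected predecessors cover at most $(1-\sigma)|Q|$ of its points, and let $E_Q$ be the uncovered part. For small $\vartheta$, Markov's inequality shows that each cube is kept with probability at least $\vartheta/2$.
\end{proof}

For a sequence of functions $F=(F_i)_{0\le i\le I}$ define
\[ \N_\rho F(x)=\max_{0\le j\le I}\Big\langle\max_{i\ge j}|F_i|\Big\rangle_{Q_j(x),\rho}. \]
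The following is a version of Lerner's principle \cite{Ler}.

\begin{prop}\label{lerner}
Let $1<r,\rho<\infty$. Suppose that for all cancellative sequences
\begin{equation}\label{goal}
\|\N_\rho(T_{\ge i}f)_i\|_r\lesssim\|f\|_r.
\end{equation}
Then $T_P$, $T_P^*$ and $A_P^*$ have $(r,\rho')$ sparse bounds.
\end{prop}

\begin{proof}
Let $\mathcal T_jf=\max_{i\le i'\le j}|\sum_{i\le l\le i'}T_lf|$. By \eqref{trunc} and monotone convergence it suffices to bound $\langle\mathcal T_If,|g|\rangle$ uniformly in $I$.

Fix $j\le I$ and $Q\in\Q_j$. Put $\lambda=\langle f\rangle_{Q^*,r}$ and $F_i=\sum_{i\le l\le j}T_l(f\one_{Q^*})$ for $i\le j$. By \eqref{goal}, the set $Z=\{x\in Q:\N_\rho F(x)>C\lambda\}$ has $|Z|\le|Q|/2$ if $C$ is large. On $Q\setminus Z$ we have $\mathcal T_jf\lesssim\lambda$, since $Q_0(x)=\{x\}$. Let $W\in\Q_{j(W)}$ be a maximal dyadic cube in $Z$. On $W$ we have
\[ \mathcal T_jf\le\mathcal T_{j(W)}f+2\max_{i>j(W)}|F_i|. \]
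The parent of $W$ meets $Q\setminus Z$, so the $\rho$-average of the last term over $W$ is $O(\lambda)$. H\"older's inequality gives
\[ \sum_{Q}|g|\,\mathcal T_jf\le C|Q|\langle f\rangle_{Q^*,r}\langle g\rangle_{Q,\rho'}+\sum_W\sum_{x\in W}|g(x)|\,\mathcal T_{j(W)}f(x). \]
Iterate this, starting from the cubes of $\Q_I$ that meet the support of $g$. The resulting cubes $Q$ form a finite $\frac12$-sparse family, so the cubes $Q^*$ form a $c$-sparse family. Now apply Lemma \ref{sigma}.
\end{proof}

\section{Multiplier approximations}\label{sec:approx}

For $\theta=a/q$ put $S(\theta)=q^{-d}\sum_{t\bmod q}e(\theta\cdot P(t))$, and let $\mathfrak S_m(x)=\sum_{\theta\in\Sigma_m}S(\theta)e(\theta\cdot x)$. Note that $|\mathfrak S_m|\le|\Sigma_m|\le2^{Cm}$. We need Bourgain's major arc approximation \cite{Bou} in the form of a kernel estimate. Its proof is given at the end of the section.

\begin{lem}\label{approx}
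Let $b$ be a bump at scale $i\ge(L_0+1)m$. For $\theta\in\Sigma_m$,
\begin{equation}\label{gauss}
\sum_tb(t)e(\theta\cdot P(t))=S(\theta)\int b+O(10^m2^{-i}).
\end{equation}
For $l\ge i-m$ the kernel of $T_b\Pi_{m,l}$ is
\[ \mathfrak S_m(x)\int b(t)\varphi_l(x+P(t))\,dt+O\big(2^{Cm-i}\omega_{\max(i,l)}(x)\big), \]
where $C$ depends only on $P$.
\end{lem}

Our first proposition removes the factor $N^\eps$ from \eqref{imp}.

\begin{prop}\label{single}
If $(\frac1r,\frac1s)\in\Omega(P)$ and $\tau>0$, then $\|A_i\|_{r\to s'}\lesssim2^{-iD\tau}$. Consequently $\langle A_if\rangle_{Q,s'}\lesssim\langle f\rangle_{Q^*,r}$ for $Q\in\Q_i$.
\end{prop}

Fix $(\frac1r,\frac1s)\in\Omega(P)$ with $\tau>0$, and put $\rho=s'>r$. Choose $r_0<r$ and $\rho<\rho_1<\rho_2$ such that $(\frac1{r_0},\frac1{\rho_2'})\in\Omega(P)$ and $\frac2{\rho_1}=\frac1\rho+\frac1{\rho_2}$. Proposition \ref{single} gives
\begin{equation}\label{local}
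\langle A_if\rangle_{Q,\rho_2}\lesssim\langle f\rangle_{Q^*,r_0}\qquad(Q\in\Q_i).
\end{equation}
Let $\M^i_\rho F(x)=\max_{j\le i}\langle F\rangle_{Q_j(x),\rho}$. This operator is of weak type $(\rho,\rho)$ on each $Q\in\Q_i$, so $\langle\M_\rho^iF\rangle_{Q,r}\lesssim\langle F\rangle_{Q,\rho}$. Also $(\N_\rho F)^r\le\sum_i(\M_\rho^iF_i)^r$, because $r<\rho$. Together with \eqref{local}, these facts give
\begin{equation}\label{lr}
\|\M_\rho^i(A_ih)\|_r\lesssim\|h\|_r,\qquad\|\N_\rho(A_ih_i)_i\|_r\lesssim\Big(\sum_i\|h_i\|_r^r\Big)^{1/r}.
\end{equation}
The same holds with $\rho_1$ or $\rho_2$ in place of $\rho$. In particular, the best constant $B=B(I)$ in
\[ \|\N_\rho(A_ih)_{i\le I}\|_r\le B\|h\|_r \]
is finite.

Let $L>L_0+2$ be a large integer depending only on $P$ and $p_0$. Given a cancellative sequence, put $U^0_l=0$, and for $m\ge1$ put
\[ \Psi_{m,l}=\Pi_{m,l-m}-\Pi_{m,l+m},\qquad U_l^m=\begin{cases}T_l,&l<Lm,\\ T_l\Psi_{m,l},&l\ge Lm.\end{cases} \]
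Write $U^m_{\ge i}=\sum_{i\le l\le I}U_l^m$ and $V^m_{\ge i}=U^m_{\ge i}-U^{m-1}_{\ge i}$. Then $T_{\ge i}=\sum_{m\ge1}V_{\ge i}^m$, and the sum is finite.

\begin{prop}\label{major}
For $m\ge1$ and $p_0'<p<p_0$,
\[ \big\|\max_i|U^m_{\ge i}f|\big\|_p\lesssim2^{\eps m}\|f\|_p,\qquad\|\N_{\rho_1}(U^m_{\ge i}f)_i\|_r\lesssim2^{\eps m}(1+B^{1/2})\|f\|_r. \]
\end{prop}

\begin{prop}\label{minor}
For $m\ge1$ we have $\|\max_i|V^m_{\ge i}f|\|_2\lesssim2^{-\gamma m}\|f\|_2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmA}(i)]
By Theorem \ref{thmA}(ii) and H\"older's inequality we may assume that $\tau>0$. Interpolating Proposition \ref{minor} with the first bound of Proposition \ref{major} gives $\|\max_i|V^m_{\ge i}f|\|_r\lesssim2^{-\gamma m}\|f\|_r$. By H\"older's inequality there is $\vartheta\in(0,1)$ with
\[ \N_\rho F\le(\N_1F)^\vartheta(\N_{\rho_1}F)^{1-\vartheta}\le\big(\M(\max_i|F_i|)\big)^\vartheta(\N_{\rho_1}F)^{1-\vartheta}. \]
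Apply this to $F_i=V^m_{\ge i}f$, use the second bound of Proposition \ref{major} with $\eps$ small, and sum over $m$. For every cancellative sequence we obtain
\[ \|\N_\rho(T_{\ge i}f)_i\|_r\lesssim(1+B^{1/2})\|f\|_r. \]
For $K_l=a_l-a_{l-1}$ we have $A_i=A_I-T_{\ge i+1}$. With \eqref{lr} this yields $B\lesssim1+B^{1/2}$, and so $B\lesssim1$. This proves \eqref{goal}, and Proposition \ref{lerner} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{approx}]
Let $\psi$ be Lipschitz and supported in $\{|t|\le2^i\}$, and let $\theta=a/q$ with $q\le2^i$. Comparing the sum over each residue class modulo $q$ with an integral gives
\[ \sum_t\psi(t)e(\theta\cdot P(t))=S(\theta)\int\psi+O(q2^{id}\,\mathrm{Lip}\,\psi). \]
The choice $\psi=b$ gives \eqref{gauss}. The kernel of $T_b\Pi_{m,l}$ is
\[ \sum_{\theta\in\Sigma_m}e(\theta\cdot x)\sum_t\psi(t)e(\theta\cdot P(t)),\qquad\psi(t)=b(t)\varphi_l(x+P(t)). \]
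Here $\mathrm{Lip}\,\psi\lesssim2^{Cm-i(d+1)}\omega_{\max(i,l)}(x)$, and the claim follows by summing over $\theta$.
\end{proof}

\section{Single scale estimate}\label{sec:single}

We prove Proposition \ref{single}. Let $(\frac1r,\frac1s)\in\Omega(P)$ with $\tau>0$. By convexity \eqref{imp} holds at this point.

\medskip
\emph{Claim.} There is $L_2$ such that $\|A_i\Pi_{m,i-m}\|_{r\to s'}\lesssim2^{\eps m-iD\tau}$ whenever $i\ge L_2m$.
\medskip

Assume the claim. Put $W_0=0$, $W_m=A_i\Pi_{m,i-m}$ for $1\le m\le i/L_2$, and $W_m=A_i$ for larger $m$. By the claim and \eqref{imp}, $\|W_m\|_{r\to s'}\lesssim2^{\eps m-iD\tau}$ for all $m$. By Lemma \ref{weyl}, $\|W_m-W_{m-1}\|_{2\to2}\lesssim2^{-\gamma m}$. Interpolating and summing over $m$, we get the desired bound on the open segment from $(\frac12,\frac12)$ to $(\frac1r,\frac1s)$. Since $\Omega(P)$ is open, every one of its points with $\tau>0$ lies on such a segment.

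\begin{proof}[Proof of the claim]
Let $j=L_1m$, where $L_1$ is large and $L_2$ is much larger. Neither depends on $\eps$. We transfer the problem to scale $j$, where the loss in \eqref{imp} is only $2^{\eps m}$.

Put $\phi(x)=\int a_i(t)\varphi_{i-m}(x+P(t))\,dt$, and fix a point $x_Q$ in each $Q\in\Q_j$. For $x\in Q$ and $y\in Q'$ we have $|\phi(x-y)-\phi(x_Q-x_{Q'})|\lesssim2^{Cm+j-i}\omega_i(x-y)$. So by Lemma \ref{approx} the kernel of $A_i\Pi_{m,i-m}$ at $x-y$ is
\[ \phi(x_Q-x_{Q'})\mathfrak S_m(x-y)+O(\omega_i(x-y)). \]
By Young's inequality the error term has norm $O(2^{-iD\tau})$.

\emph{The arithmetic factor.} We show that for all $Q,Q'\in\Q_j$,
\begin{equation}\label{arith}
\big\langle|Q'|^{-1}\mathfrak S_m*(f\one_{Q'})\big\rangle_{Q,s'}\lesssim2^{\eps m}\langle f\rangle_{Q',r}.
\end{equation}
Let $u=|Q'|^{-1}\mathfrak D_m*(f\one_{Q'})$. It is a trigonometric polynomial with frequencies in $\Sigma_m$ and coefficients bounded by $\langle f\rangle_{Q',1}$. By \eqref{gauss}, the function on the left of \eqref{arith} equals $A_ju+O(2^{Cm-j}\langle f\rangle_{Q',1})$. By \eqref{imp}, $\langle A_ju\rangle_{Q,s'}\lesssim2^{\eps j}\langle u\rangle_{Q^*,r}$. It remains to prove that
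\begin{equation}\label{cell}
\langle u\rangle_{Q^*,r}\lesssim2^{\eps m}\langle f\rangle_{Q',r}.
\end{equation}
Put $v=x_Q-x_{Q'}$. For $x\in Q^*$ and $y\in Q'$, the point $z=\delta_{-j}(x-y-v)$ lies in a fixed cube. Choose a Schwartz function $\chi$ that is positive on this cube, with $\widehat\chi$ supported in $[-\frac12,\frac12]^n$. On the cube we may write $1/\chi(z)=\int e(z\cdot\xi)\,d\lambda(\xi)$ with a finite measure $\lambda$. Thus on $Q^*\times Q'$ the kernel $|Q'|^{-1}\mathfrak D_m(x-y)$ is a superposition of modulations of $2^{-jD}\chi(z)\mathfrak D_m(x-y)$. The latter is the kernel of $\Theta^{[m]}$ for $\Theta(\zeta)=\widehat\chi(\delta_j\zeta)e(-v\cdot\zeta)$. The multiplier norm of $\Theta$ is $O(1)$ uniformly in $v$, so Theorem \ref{IW} gives \eqref{cell}.

\emph{The real factor.} Put $\psi_l(x)=\int a_l(t)\omega_{l-m}(x+P(t))\,dt$. Then $|\phi|\lesssim\psi_i$, and $\psi_i$ is essentially constant at scale $j$. Let $F$ and $G$ be the step functions on $\R^n$ that equal $\langle f\rangle_{Q,r}$ and $\langle g\rangle_{Q,s}$ on the box defining $Q\in\Q_j$. They have the same norms as $f$ and $g$. By \eqref{arith}, the main term contributes $O(2^{\eps m}\langle\psi_i*F,G\rangle)$ to $\langle A_i\Pi_{m,i-m}f,g\rangle$. So we need $\beta_i\lesssim2^{\eps m}$, where $\beta_l$ is $2^{lD\tau}$ times the $L^r(\R^n)\to L^{s'}(\R^n)$ norm of convolution with $\psi_l$.

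Let $P^\circ$ consist of the top degree parts of the components of $P$. For $|t|\le1$ we have $\delta_{-l}P(2^lt)=P^\circ(t)+O(2^{-l})$. Hence for $l\ge km$,
\[ 2^{lD}\psi_l(\delta_lx)\approx\int a_0(t)\,\omega_{-m}(x+P^\circ(t))\,dt. \]
The right side is independent of $l$, so $\beta_i\approx\beta_j$. Since $j\ge km$, a change of $t$ by $O(1)$ changes $\omega_{j-m}(x+P(t))$ by a bounded factor when $|t|\le2^j$. Therefore
\[ \psi_j*F(x)\lesssim\sum_{t\in\Z^d}a_{j+1}(t)\,(\omega_{j-m}*F)(x+P(t)). \]
The function $\omega_{j-m}*F$ is essentially constant on unit cubes. Applying \eqref{imp} on each coset of $\Z^n$ gives $\beta_j\lesssim2^{\eps j}$, as required.
\end{proof}

\section{Major arc estimate}\label{sec:major}

We prove Proposition \ref{major}. Put $w=Lm$ and drop $m$ from $U_l^m$ and $\Psi_{m,l}$. There are $w$ scales $l<w$. Each of them is acceptable on its own, by $|U_lf|\lesssim A_l|f|$ and \eqref{lr}. So we discard them and assume that $I\ge w$. For $w\le l\le I$ put
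\[ \Theta_l(\zeta)=(\eta_{l-m}-\eta_{l+m})(\zeta)\int K_l(t)e(\zeta\cdot P(t))\,dt,\qquad R^*f=\max_{i\ge w}\Big|\sum_{l\ge i}\Theta_l^{[m]}f\Big|. \]
The operators $\Theta_l^{[m]}$ contain no Gauss sums. Lemma \ref{LP} and Khintchine's inequality give
\begin{equation}\label{RG}
\|R^*f\|_p+\|G\|_p\lesssim2^{\eps m}\|f\|_p,\qquad\text{where }G=\Big(\sum_{w\le l\le I}|\Psi_lf|^2\Big)^{1/2}.
\end{equation}

\emph{Claim 1.} If $w\le j\le I$ and $y\in Q_j(x)$, then
\begin{equation}\label{point}
\max_{i\ge j}|U_{\ge i}f(y)|\lesssim\sum_{j\le l\le \min(j+w,I)}A_l|\Psi_lf|(y)+A_j(R^*f)(y)+\M(R^*f)(x)+\M f(x).
\end{equation}

\begin{proof}
The first term accounts for the scales $l\le j+w$, so let $i>j+w$. By Lemma \ref{approx} the kernel of $U_l$ is $\mathfrak S_m\check\Theta_l+O(2^{Cm-l}(\omega_l+\omega_{l+m}))$. By \eqref{HL} these errors contribute $O(\M f(x))$ in total if $L$ is large.

Put $h=\sum_{l\ge i}\Theta_l^{[m]}f$ and $l_0=j+w-m$. Then $|h|\le R^*f$, and $\eta_{l_0}=1$ on the support of $\Theta_l$ for each $l\ge i$. Comparing multipliers, we find
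\[ \sum_{l\ge i}(\mathfrak S_m\check\Theta_l)*f=(\mathfrak S_m\varphi_{l_0})*h,\qquad\Pi_{m,l_0}h=h. \]
For $|t|\le2^j$ we have $\varphi_{l_0}(\cdot+P(t))=\varphi_{l_0}+O(2^{j-l_0}\omega_{l_0})$. So Lemma \ref{approx} with $b=a_j$ shows that the kernel of $A_j\Pi_{m,l_0}$ is
\[ \mathfrak S_m\varphi_{l_0}+O\big(2^{Cm}(2^{-j}+2^{j-l_0})\omega_{l_0}\big)=\mathfrak S_m\varphi_{l_0}+O(\omega_{l_0}), \]
again if $L$ is large. Hence $(\mathfrak S_m\varphi_{l_0})*h=A_jh+O(\omega_{l_0}*|h|)$, and \eqref{HL} proves the claim.
\end{proof}

Taking $j=w$ and $y=x$ in \eqref{point} and using \eqref{RG}, we obtain the first bound of Proposition \ref{major}. For the second bound we need a vector-valued estimate. Put $h_l=|\Psi_lf|$ for $w\le l\le I$ and $h_l=0$ for $l<w$.

\medskip
\emph{Claim 2.} $\|\N_{\rho_1}(A_lh_l)_l\|_r\lesssim B^{1/2}\|G\|_r$.

\begin{proof}
By Cauchy--Schwarz, $A_lh_l\le(A_lG)^{1/2}(A_l(h_l^2/G))^{1/2}$. By H\"older's inequality and the choice of $\rho_1$,
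\[ \N_{\rho_1}(A_lh_l)_l\le\big(\N_\rho(A_lG)_l\big)^{1/2}\big(\N_{\rho_2}(A_l(h_l^2/G))_l\big)^{1/2}. \]
Estimate the first factor by the definition of $B$. Estimate the second by \eqref{lr}, noting that $\sum_l(h_l^2/G)^r\le G^r$.
\end{proof}

Now take $\rho_1$-averages over $Q_j(x)$ in \eqref{point}. By \eqref{local}, the average of $A_j(R^*f)$ is $O(\M((R^*f)^{r_0})(x)^{1/r_0})$. For a cube $Q_j(x)$ with $j<w$, use \eqref{point} at level $w$ instead, which is allowed since $Q_j(x)\subset Q_w(x)$. Altogether,
\[ \N_{\rho_1}(U_{\ge i}f)_i\lesssim w\,\N_{\rho_1}(A_lh_l)_l+\M\big((R^*f)^{r_0}\big)^{1/r_0}+\M^w_{\rho_1}(A_wR^*f)+\M f. \]
Since $r_0<r$, the second bound follows from Claim 2, \eqref{lr} and \eqref{RG}. \qed

\section{Minor arc estimate}\label{sec:minor}

We prove Proposition \ref{minor}. The case $m=1$ is contained in Proposition \ref{major}. We first show that for all $l$ and all $m\ge1$,
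\begin{equation}\label{l2}
\|T_l-U_l^m\|_{2\to2}\lesssim2^{-\gamma m}.
\end{equation}
We may assume that $l\ge Lm$. Then $T_l-U_l^m=T_l(1-\Pi_{m,l-m})+T_l\Pi_{m,l+m}$. Lemma \ref{weyl} bounds the first term. The multiplier of the second term is supported at points $\theta+\zeta$ with $\theta\in\Sigma_m$ and $|\zeta\cdot P(t)|\lesssim2^{-m}$ for $|t|\le2^l$. By \eqref{gauss} and $\int K_l=0$, it is $O(10^m2^{-l}+2^{-m})$. This proves \eqref{l2}.

Let $m\ge2$ and $V_l=U_l^m-U_l^{m-1}$. By \eqref{l2}, $\|V_l\|_{2\to2}\lesssim2^{-\gamma m}$. At most $L$ of the operators $V_l$ with $l<Lm$ are nonzero, and we estimate these separately. The others satisfy the hypothesis of Lemma \ref{LP}(c). By disjointness of supports, their sum over a residue class modulo $2m+2$ has norm $O(2^{-\gamma m})$ on $\ell^2$. Parts (b) and (c) of Lemma \ref{LP} now give the bound $m2^{\eps m}2^{-\gamma m}$, which suffices. \qed

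\section{The sparse region}\label{sec:region}

Let $E,F\subset\Z^n$ be finite and let $\Lambda=\{t\in\Z^d:|t|\le N\}$. An \emph{edge} is a pair $(x,t)\in F\times\Lambda$ with $x+P(t)\in E$. It joins $x$ to $x+P(t)$ and has \emph{label} $t$. Let $X>0$ be the number of edges, and put $\alpha=X/|F|$ and $\beta=X/|E|$. Suppose that for some $r,s$ with $\tau>0$ we always have
\begin{equation}\label{rwt}
X\lesssim N^{d-D\tau+\eps}|E|^{1/r}|F|^{1/s}.
\end{equation}
Then $(\frac1r,\frac1s)\in\overline{\Omega(P)}$, by real interpolation with the trivial bounds on $\ell^p$. So $\mathcal R_M\subset\Omega(P)$ follows from \eqref{rwt} with $\frac1r=\frac1s=\frac M{2M-1}$.

To \emph{prune} the graph, successively delete vertices in $F$ of degree less than $\alpha/2$ and vertices in $E$ of degree less than $\beta/2$. Fewer than $X$ edges are lost, so a nonempty graph remains.

\subsection{General mappings}
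We prove Theorem \ref{thmA}(ii). Let $\Gamma(t)=(t^\ba)_{0<|\ba|\le k}$, whose degrees add up to $\mathcal K_d$. Let $\mathsf S_N(\xi)=\sum_{|t|\le N}e(\xi\cdot\Gamma(t))$. The mean value theorem of Wooley and of Bourgain, Demeter and Guth \cite{Woo16,BDG} for $d=1$, and of Guo and Zhang \cite[Theorem 1.1]{GZ} for $d\ge2$, states that
\[ \int|\mathsf S_N|^{2M}\lesssim N^\eps\Big(N^{Md}+\sum_{j=1}^dN^{(2M-1)j+d-\mathcal K_j}\Big), \]
where the integral is over the torus. (For $k=1$ this is trivial.) The difference $\mathcal K_j-\mathcal K_{j-1}$ is the sum of the degrees of the monomials in $j$ variables of degree at most $k$ that contain the last variable, so it is nondecreasing in $j$. Hence for $M=M(d,k)$ the right side is $O(N^{2Md-\mathcal K_d+\eps})$.

\begin{lem}\label{shift}
Let $M=M(d,k)$. For every $z\in\Z^n$, the equation $\sum_{i=1}^{2M-1}(-1)^{i-1}P(t_i)=z$ has $O(N^{(2M-1)d-D+\eps})$ solutions with $|t_i|\le N$.
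\end{lem}

\begin{proof}
First let $R(y)$ be the number of solutions of $\sum(-1)^{i-1}\Gamma(t_i)=y$. Put $y_0=1$, which is the sum of the signs. For every solution and every $u\in\Z^d$,
\[ \sum_i(-1)^{i-1}(t_i+u)^\ba=y_\ba+\sum_{0\ne\mathbf b\le\ba}\binom{\ba}{\mathbf b}y_{\ba-\mathbf b}u^{\mathbf b}=y_\ba+(L_y\Gamma(u))_\ba. \]
Since $y_0=1$, the integer matrix $L_y$ is unipotent, and so its transpose preserves measure on the torus. Let $u$ range over $|u|\le N$. Orthogonality and H\"older's inequality give
\[ N^dR(y)\lesssim\int|\mathsf S_{2N}(\xi)|^{2M-1}|\mathsf S_N(L_y^T\xi)|\,d\xi\lesssim N^{2Md-\mathcal K_d+\eps}. \]
For general $P$ we sum $R(y)$ over all $y$ with $\sum y_\ba c_\ba=z$ and $|y_\ba|\lesssim N^{|\ba|}$. Such a $y$ is determined by its non-pivot coordinates, so there are $O(N^{\mathcal K_d-D})$ of them.
\end{proof}

In the pruned graph, at least $(\alpha/2)^M(\beta/2)^{M-1}$ walks of length $2M-1$ start at any given vertex in $F$. They end in $E$, so Lemma \ref{shift} gives
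\[ \alpha^M\beta^{M-1}\lesssim N^{(2M-1)d-D+\eps}|E|. \]
This is \eqref{rwt} with $\frac1r=\frac1s=\frac M{2M-1}$, and Theorem \ref{thmA}(ii) follows.

In cases (b) and (c) of Theorem \ref{thmB} we have $D=\mathcal K_d$ and $\mathcal K_d-\mathcal K_{d-1}\le2\mathcal K_d/d-1$. This inequality is clear for $d\le2$ and for $k=1$. For $k=2$ it reads $2d+1\le2d+3$. Hence $M(d,k)=D/d$ and $\mathcal R_{D/d}\subset\Omega(P)$.

\subsection{Curves of low degree}
Let $d=1$. In case (a) it remains to treat the types $(2)$, $(3)$, $(1,3)$, $(1,4)$ and $(2,3)$. We also treat the type $(4)$ in part. Bounded labels contribute $O(\min(|E|,|F|))$ edges, and the power of $N$ that we need in \eqref{rwt} is positive. So after a dyadic decomposition and a reflection we may assume that $\Lambda=(N/2,N]\cap\Z$ with $N$ large. Put $\mu=\alpha\beta/N$. The estimate \eqref{rwt} at the vertex of $\mathcal R_D$ is equivalent to
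\begin{equation}\label{target}
|F|\gtrsim N^{-\eps}\beta\mu^{D-1}.
\end{equation}
Since $|F|\gtrsim\beta\ge\mu$, we may assume that $\mu\ge N^\eps$.

Write $\Delta_hP(t)=P(t+h)-P(t)$. Let $X_j$ be the number of tuples $(x,t,h_1,\dots,h_j)$ such that the $h_i$ are nonzero, all $2^j$ sums of $t$ and some of the $h_i$ lie in $\Lambda$, and
\[ x\in F,\qquad x'=x-\Delta_{h_1}\cdots\Delta_{h_j}P(t)\in F. \]
Two edges at $y\in E$ with labels $t\neq t+h$ give a tuple $(y-P(t),t,h)$ counted by $X_1$. In the same way, two tuples counted by $X_j$ that differ only in $t$ give a tuple counted by $X_{j+1}$, whose two points are their two values of $x'$. Both maps are injective. So by Cauchy--Schwarz,
\[ X^2\le|E|(X+X_1),\qquad X_j^2\le N^j|F|(X_j+X_{j+1}). \]
Since $\beta\ge\mu$ is large, it follows that
\begin{equation}\label{Xj}
X_1\gtrsim N\mu|F|,\qquad X_2\gtrsim N\mu^2|F|,\qquad\max(X_2,X_3)\gtrsim\mu^4|F|.
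\end{equation}
For the last bound use $X_3$ if $\mu^2\ge CN$, and $X_2$ otherwise.

Let $1\le j<k$. The last coordinate of $x-x'$ is $h_1\cdots h_j$ times an integer polynomial of degree $k-j\geq1$ in $t$. It is nonzero by the mean value theorem, since $N$ is large. By the divisor bound, each pair $(x,x')$ therefore arises from $O(N^\eps)$ tuples.

\emph{Types $(2)$, $(3)$ and $(4)$.} We have $X_j\lesssim N^\eps|F|^2$ for $j<k$. For $k=2,3$, \eqref{Xj} gives $|F|\gtrsim N^{1-\eps}\mu^{k-1}$, which implies \eqref{target} because $\beta\le N$. For $k=4$ it gives $|F|\gtrsim N^{-\eps}\mu^4$. This is \eqref{rwt} at $(\frac12,\frac58)$, and by symmetry we also get $(\frac58,\frac12)$. So $\Omega(P)$ contains $\mathcal R_4\cap\{\frac1r+\frac1s<\frac98\}$, as stated in the introduction.

\emph{Types $(1,3)$ and $(1,4)$.} For $j\ge2$ the points $x,x'$ have the same first coordinate, that is, they lie on one vertical line. By \eqref{Xj}, some vertical line thus contains $\gtrsim N^{-\eps}\mu^k$ points of $F$. Now delete from $F$ the $\lfloor\beta/2\rfloor$ fullest vertical lines. Each $y\in E$ has at most one edge to each line, so at least $X/2$ edges remain. The same argument finds a remaining line with $\gtrsim N^{-\eps}\mu^k$ points, and every deleted line has at least as many. This gives \eqref{target}, since $D=k+1$.

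\emph{Type $(2,3)$.} Here we use consecutive labels, an idea familiar from the study of convex sets \cite{HRR}. At each $y\in E$ list the labels in increasing order. The \emph{gap} of an edge is the distance from its label to the next one. At least $X/2$ edges have a gap. So for some integer $H\ge1$ there are $X'\gtrsim X/\log N$ edges with gap in $[H,2H)$, and we call these \emph{good}. Put $\alpha'=X'/|F|$ and $\beta'=X'/|E|$. The good labels at each $y$ are $H$-separated, so $\beta'\le N/H$. Hence $\mu':=\alpha'/(4H)\ge\alpha'\beta'/(4N)$, and both $\mu'$ and $\beta'$ are large.

For $h\in[H,2H)$ let $G_h$ be the following bipartite graph on two copies of $F$. Each good edge $(x,t)$ with gap $h$ joins $x$ to $x-\Delta_hP(t)\in F$. In every $G_h$, successively delete vertices of degree less than $\mu'$. At most $2H|F|\mu'=X'/2$ good edges are lost. Let $R=[-CHN,CHN]\times[-CHN^2,CHN^2]$. We claim that
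\begin{equation}\label{rich}
|F\cap(x+R)|\gtrsim N^{-\eps}\mu'^3\qquad\text{if $(x,t)$ is a surviving edge for some $t$.}
\end{equation}
Indeed, in the corresponding graph $G_h$ there are $\gtrsim\mu'^3$ walks from $x$ with labels $t_1\ne t_2\ne t_3$. Such a walk ends at $x-\Delta_hP(t_1)+\Delta_hP(t_2)-\Delta_hP(t_3)\in F\cap(x+R)$. Since $\Delta_hP$ has type $(1,2)$, the endpoint determines $t_1-t_2+t_3$ and $t_1^2-t_2^2+t_3^2$. Hence it determines
\[ (t_1-t_2+t_3)^2-(t_1^2-t_2^2+t_3^2)=2(t_1-t_2)(t_3-t_2)\ne0. \]
The divisor bound gives \eqref{rich}.

Next regard the surviving edges as a graph between $F$ and $E$, and prune it. Its degrees are then at least $\alpha'/4$ in $F$ and $\beta'/4$ in $E$. Fix a vertex $x_0\in F$, and consider the walks of length two from $x_0$ with labels $t_1,t_2$ such that $|t_1-t_2|\ge\beta'H/32$. By $H$-separation there are $\gtrsim\alpha'\beta'$ of them. Each endpoint $x_0+P(t_1)-P(t_2)$ satisfies \eqref{rich}. We shall show that a translate of $R$ contains the endpoints of $O(N/\beta')$ of these walks. It then follows that
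\[ |F|\gtrsim N^{-\eps}\,\alpha'\beta'\,\frac{\beta'}N\,\mu'^3\gtrsim N^{-2\eps}\beta\mu^4, \]
which is \eqref{target}.

Fix a translate of $R$. For given $t_1$ there are $O(1)$ choices of $t_2$, by $H$-separation and $|P_1'|\approx N$. To count the choices of $t_1$, write $v=P_1(t)/N^2$ and $P_2(t)/N^3=\phi(v)$ for real $t\in[N/2,N]$. Then $|dv/dt|\approx1/N$, $|\phi'|\lesssim1$ and $|\phi''|\approx1$. The translate determines $w=v_1-v_2$ and $\phi(v_1)-\phi(v_2)$ up to $O(H/N)$. Since $|w|\gtrsim\beta'H/N$, it determines
\[ \frac{\phi(v_1)-\phi(v_2)}{w}=\int_0^1\phi'(v_1-uw)\,du \]
up to $O(1/\beta')$. As $|\phi''|\approx1$ and $H/N\le1/\beta'$, this determines $v_1$ up to $O(1/\beta')$. So there are $O(N/\beta')$ choices of $t_1$, as required.

We have now shown that $\mathcal R_{D/d}\subset\Omega(P)$ in all cases of Theorem \ref{thmB}.

\subsection{Necessary conditions}
Assume the growth condition of Theorem \ref{thmA}(iii), which holds in all cases of Theorem \ref{thmB}. Let $T$ have an $(r,s)$ sparse bound. We may assume that $\tau>0$, since all other points lie in the closed regions in question. Suppose that $f$ and $g$ are supported in a $P$-cube of sidelength $O(N)$, and that every $P$-cube meeting both supports has sidelength $\gtrsim N$. A sparse family contains $O(1)$ cubes of each dyadic size that meet both supports. Summing a geometric series gives
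\begin{equation}\label{nec}
|\langle Tf,g\rangle|\lesssim N^{-D\tau}\|f\|_r\|g\|_s.
\end{equation}

Let $Y_N=P(\{t\in\Z^d:N/2<|t|\le N\})$ with $N$ large. Take $f=\one_{\{0\}}$, and let $g$ be unimodular on $-Y_N$ and zero elsewhere. With a suitable choice of phases, the left side of \eqref{nec} is $\gtrsim1$ for $T=A_P^*$. The same is true for $T=T_P$ under the hypotheses of Theorem \ref{thmB}. Since $|Y_N|\lesssim N^d$, we get $D\tau\le d/s$. Taking instead $g=\one_{\{0\}}$ and $f$ supported on $Y_N$ gives $D\tau\le d/r$. These two inequalities describe $\overline{\mathcal R_{D/d}}$. The same test functions in \eqref{imp} show that $\Omega(P)\subset\mathcal R_{D/d}$. This completes the proof of Theorem \ref{thmB}.

Finally let $T=A_P^*$, and let $\mathsf A_N^\circ$ be the part of $\mathsf A_N$ with $|t|>N/2$. Partition $\Z^n$ into $P$-cubes of sidelength $cN$ with $c$ small. Each cube interacts through $\mathsf A_N^\circ$ with $O(1)$ others, and \eqref{nec} applies to every interacting pair. Summing over the pairs gives $\|\mathsf A_N^\circ\|_{r\to s'}\lesssim N^{-D\tau}$. Since $D\tau\le d$, summing over dyadic shells gives \eqref{imp}. This proves Theorem \ref{thmA}(iii). \qed

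\begin{thebibliography}{99}
\bibitem{AHR} T. C. Anderson, B. Hu, J. Roos, \emph{Sparse bounds for discrete singular Radon transforms}, arXiv:1911.03006.
\bibitem{BFP} F. Bernicot, D. Frey, S. Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on--Zygmund theory}, Anal. PDE 9 (2016).
\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).
\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).
\bibitem{BH} J. Brandes, K. Hughes, \emph{On the inhomogeneous Vinogradov system}, arXiv:2110.02366.
\bibitem{Chr} M. Christ, \emph{Convolution, curvature, and combinatorics: a case study}, Int. Math. Res. Not. (1998).
\bibitem{CKL} A. Culiuc, R. Kesler, M. T. Lacey, \emph{Sparse bounds for the discrete cubic Hilbert transform}, Anal. PDE 12 (2019).
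\bibitem{DDL} S. Dasu, C. Demeter, B. Langowski, \emph{Sharp $\ell^p$-improving estimates for the discrete paraboloid}, J. Fourier Anal. Appl. 27 (2021).
\bibitem{DHV} S. Dendrinos, K. Hughes, M. Vitturi, \emph{Some subcritical estimates for the $\ell^p$-improving problem for discrete curves}, arXiv:2012.06247.
\bibitem{GT} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012); erratum, 179 (2014).
\bibitem{GZ} S. Guo, R. Zhang, \emph{On integer solutions of Parsell--Vinogradov systems}, Invent. Math. 218 (2019).
\bibitem{HKLMY} R. Han, V. Kova\v{c}, M. T. Lacey, J. Madrid, F. Yang, \emph{Improving estimates for discrete polynomial averages}, J. Fourier Anal. Appl. 26 (2020).
\bibitem{HLY} R. Han, M. T. Lacey, F. Yang, \emph{Averages along the square integers: $\ell^p$-improving and sparse inequalities}, Tunis. J. Math. 3 (2021).
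\bibitem{HRR} B. Hanson, O. Roche-Newton, M. Rudnev, \emph{Higher convexity and iterated sum sets}, Combinatorica 42 (2022).
\bibitem{IW} A. D. Ionescu, S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. 19 (2006).
\bibitem{Kim} J. Kim, \emph{On discrete fractional integral operators and related Diophantine equations}, arXiv:1106.0203.
\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.
\bibitem{KMSZ} D. Kosz, M. Mirek, W. S{\l}omian, J. Zhang, \emph{Remarks on the Ionescu--Wainger multiplier theorem}, arXiv:2606.12663.
\bibitem{Ler} A. K. Lerner, \emph{A weak type estimate for rough singular integrals}, Rev. Mat. Iberoam. 35 (2019).
\bibitem{MST} M. Mirek, E. M. Stein, B. Trojan, \emph{$\ell^p(\Z^d)$-estimates for discrete operators of Radon type: maximal functions and vector-valued estimates}, J. Funct. Anal. 277 (2019).
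\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. USA 75 (1978).
\bibitem{Obe} D. M. Oberlin, \emph{Two discrete fractional integrals}, Math. Res. Lett. 8 (2001).
\bibitem{Slo} W. S{\l}omian, \emph{Bootstrap methods in bounding discrete Radon operators}, arXiv:2203.16880.
\bibitem{Ste} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem{Woo16} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016).
\bibitem{Woo22} T. D. Wooley, \emph{Subconvexity and the Hilbert--Kamke problem}, arXiv:2201.02699.
\end{thebibliography}
\end{document}
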